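\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=2.8cm,top=3.1cm,bottom=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[On Almgren's problem and the isoperimetric profile]{On Almgren's problem for drops in a convex potential and a Brunn-Minkowski inequality for the isoperimetric profile}
\author{Claude}
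\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 49Q20, 52A40}

\begin{abstract}
We study Almgren's question of whether a set of given volume which minimizes the sum of its perimeter and a convex potential energy must be convex. For the Euclidean perimeter we answer it affirmatively, in every dimension and for every volume. We also show that the minimizer is unique up to translation.

The potential may take the value $+\infty$. In particular, the subsets of least perimeter and given volume of any convex body are convex. We prove a Brunn-Minkowski inequality for this least perimeter, jointly in the body and in the volume.

The main step is to show that every convex stationary drop is a global minimizer. Our argument resembles the Reilly formula approach to Brunn-Minkowski inequalities of Kolesnikov and Milman and of Hosle, Kolesnikov and Livshyts, with the Neumann problem replaced by its Monge-Amp\`ere analogue. The required extension of the normal field comes from the hyperbolic convex hull of the drop.
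\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq 2$. Recall that the energy of a liquid drop $E\subset\R^n$ in a potential $g$ is
\begin{equation}\label{energy}
\F_g(E)=P(E)+\int_E g\,dx,
\end{equation}
where $P$ is the perimeter in the sense of De Giorgi. One minimizes (\ref{energy}) among measurable sets of given volume $|E|=v$. When $g=0$ the minimizers are balls, by the isoperimetric inequality. The following question is attributed to Almgren; see McCann \cite{McC98}, Figalli and Maggi \cite{FM}, and De Philippis and Goldman \cite{DG}.

\begin{problem}[Almgren]\label{almgren}
Suppose that $g$ is convex and tends to infinity at infinity. Is every minimizer of $\F_g$ among sets of volume $v$ convex?
\end{problem}

McCann \cite{McC98} showed that in the plane a minimizer is a finite union of convex components. De Philippis and Goldman \cite{DG} proved connectedness of minimizers, and deduced a positive answer in the plane. In higher dimensions, convexity was obtained for large volumes by Caselles and Chambolle \cite{CC}, and for small volumes by Figalli and Maggi \cite{FM}. See Indrei and Karakhanyan \cite{IK} for results in $\R^3$ under additional hypotheses.

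An important special case arises when $g$ vanishes on a convex body $\Omega$ and equals $+\infty$ outside. The minimal energy is then the isoperimetric profile
$$I_\Omega(v)=\inf\{P(E):\ E\subset\Omega,\ |E|=v\},$$
in which the whole boundary of $E$ is counted. Here convexity of minimizers was shown by Stredulinsky and Ziemer \cite{SZ} in the plane and under a ``great circle'' condition on $\Omega$, and by Rosales \cite{Ros} for bodies of revolution. Alter, Caselles and Chambolle \cite{ACC} treated volumes above that of the Cheeger set of $\Omega$. To the best of our knowledge, for $n\geq 3$ both Problem \ref{almgren} and this special case have remained open.

Our main result is the following.

\begin{theorem}\label{main}
Let $g:\R^n\to\R\cup\{+\infty\}$ be convex and lower semicontinuous, with $g(x)\to+\infty$ as $|x|\to\infty$, and let $0<v<|\{g<\infty\}|$. Then there is a convex body $K$ of volume $v$, with $\F_g(K)<\infty$, such that
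$$\F_g(E)\geq \F_g(K)$$
for every measurable set $E$ of volume $v$. If equality holds, then $E$ coincides with a translate of $K$ up to a null set.
\end{theorem}

\begin{corollary}\label{container}
Let $\Omega\subset\R^n$ be a convex body and $0<v\leq|\Omega|$. Up to null sets, the subsets of $\Omega$ of volume $v$ and least perimeter are convex, and are translates of each other.
\end{corollary}

We call a convex body $K$ with $C^2$ boundary \emph{stationary} for $g$ if it satisfies the Euler-Lagrange equation
\begin{equation}\label{EL}
H+g=\lambda\quad\text{on }\partial K
\end{equation}
for some $\lambda\in\R$, where $H$ is the sum of the principal curvatures. Theorem \ref{main} rests on the fact that, for convex bodies, this necessary condition is also sufficient.

\begin{theorem}\label{stationary}
Let $g\in C^1(\R^n)$ be convex, and let $K$ be a convex body which is stationary for $g$. Then $\F_g(E)\geq\F_g(K)$ for every bounded measurable set $E$ with $|E|=|K|$.
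\end{theorem}

The same argument gives an inequality of Brunn-Minkowski type.

\begin{theorem}\label{BM}
Let $\Omega_0,\Omega_1\subset\R^n$ be convex bodies, let $0<v_i\leq|\Omega_i|$, and let $t\in(0,1)$. Put $\Omega=(1-t)\Omega_0+t\Omega_1$ and $v=v_0^{1-t}v_1^t$. Then
$$\frac{I_\Omega(v)}{v}\leq (1-t)\frac{I_{\Omega_0}(v_0)}{v_0}+t\,\frac{I_{\Omega_1}(v_1)}{v_1}.$$
\end{theorem}

Taking $v_0=v_1$, we see that $I_\Omega(v)$ is convex in $\Omega$ with respect to Minkowski addition. Minimizing over $v_0$ and $v_1$, we recover the known convexity of the Cheeger constant.

\begin{remark}
Problem \ref{almgren} is also posed for anisotropic surface energies, and several of the works cited above allow them. We only treat the Euclidean perimeter. Lemma \ref{dome} uses the Euclidean structure in an essential way, and we make no claim about general anisotropies.
\end{remark}

Our method has parallels with the work of Hosle, Kolesnikov and Livshyts \cite{HKL} on the $L_p$-Brunn-Minkowski conjecture, which builds on Kolesnikov and Milman \cite{KM1}, \cite{KM2}. In \cite{HKL}, a variation of $\partial K$ is extended to a field of constant divergence in $K$ by solving a Neumann problem. The boundary terms are moved inside by Reilly's formula \cite{Rei} and the divergence theorem, and the resulting interior integrals are estimated by matrix inequalities. We use a similar integration by parts, with two fields in place of one. The first is the displacement of a map of constant Jacobian from $K$ to $E$, in the spirit of Gromov's proof of the isoperimetric inequality and its version with the Brenier map (see \cite{FMP}). The second is an extension $Y$ of the normal field of $\partial K$ with $|Y|\leq 1$. The matrix inequality holds if the eigenvalues of $DY$ are positive and the $n-1$ largest of them add up to at most $\lambda-g$.

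The main new observation is that (\ref{EL}) produces such an extension. It is the horizontal part of the normal to the hyperbolic convex hull of $K$ in the upper half-space, a classical object (see Epstein and Marden \cite{EM}). Our estimate of its curvatures is in the spirit of the convex envelope method of Alvarez, Lasry and Lions \cite{ALL}.

Section 2 contains the integration by parts. In Section 3 we construct the extension of the normal field. In Section 4 we prove Theorem \ref{stationary} and derive its infinitesimal form, which is used in Section 5 to construct stationary bodies. Theorems \ref{main} and \ref{BM} are proved in Sections 6 and 7.

\section{A Reilly-type identity and integration by parts}

For a convex body $K$ we denote by $h_K$ its support function, by $n_x$ its outer unit normal and by $\II$ its second fundamental form. A body is of class $C^\infty_+$ if its boundary is smooth and $\II>0$. We write $P(E;O)$ for the perimeter of $E$ in an open set $O$, and $\partial^*E$ for the reduced boundary. For a convex function $\varphi$, the symbol $\nabla^2\varphi$ stands for the Hessian in the sense of Alexandrov. It is the absolutely continuous part of the distributional Hessian, whose singular part is non-negative. The gradients and Hessians of the standard mollifications of $\varphi$ converge almost everywhere to $\nabla\varphi$ and $\nabla^2\varphi$. We refer to \cite{EG} and \cite{Sch} for this background.

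For a symmetric operator $A$ on an $n$-dimensional Euclidean space, let
$$\Sigma(A)=\tr A-\lambda_{\min}(A)$$
be the sum of its $n-1$ largest eigenvalues.

\begin{definition}
Let $M\subset\R^n\times\R$ be a convex body of class $C^\infty_+$, symmetric under $(x,t)\mapsto(x,-t)$, and let $f\in C^1(\R^n)$ be concave. The pair $(M,f)$ is called admissible if the second fundamental form of $M$ satisfies $\Sigma(\II)\leq f(x)$ at every point $(x,t)\in\partial M$.
\end{definition}

Fix an admissible pair for the rest of this section. Let $L$ be the projection of $M$ onto $\R^n$. It is of class $C^\infty_+$, since $h_L=h_M(\cdot,0)$. The lower half of $\partial M$ is the graph of a convex function $u$ on $L$. Its Legendre transform is $u^*(p)=h_M(p,-1)$, and $\nabla u$ is a diffeomorphism from $\inter L$ onto $\R^n$. Put
$$\Phi(p)=\sqrt{1+|p|^2},\qquad Y=\nabla\Phi(\nabla u),\qquad q=\dv Y-f,\qquad \beta=\int_{\partial L}(f-H),$$
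where $H$ is the mean curvature of $\partial L$.

\begin{lemma}\label{field}
The field $Y$ is smooth up to $\partial L$, and the eigenvalues of $DY-qI$ are non-negative. On $\partial L$ we have $Y=n_x$, $f\geq H$ and
\begin{equation}\label{bdry}
(DY-qI)^Tn_x=(f-H)n_x.
\end{equation}
In particular, $\int_L\dv Y=P(L)$ and $\int_Lq=P(L)-\int_Lf$.
\end{lemma}
\begin{proof}
The eigenvalues of $DY=\nabla^2\Phi(\nabla u)\nabla^2u$ are the principal curvatures of the graph of $u$. Admissibility says exactly that the smallest of them is at least $q$.

The inverse of $Y$ is the map $\xi\mapsto(\nabla_\xi h_M)(\xi,-\sqrt{1-|\xi|^2})$ on the open unit ball. The function $\nabla_\xi h_M(\xi,\tau)$ is smooth off the origin and even in $\tau$, so it is a smooth function of $(\xi,\tau^2)$ by Whitney's theorem \cite{Wh}. Hence this map extends to a smooth bijection of the closed ball onto $L$, equal to $\nabla h_L$ on the sphere. Its Jacobian is the product of the principal radii of $M$, which is bounded away from zero. Therefore $Y$ is smooth on $L$, and $Y=n_x$ on $\partial L$.

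Since $|Y|=1$ on $\partial L$, there we have $(DY)^Tn_x=\frac12\nabla|Y|^2=\mu\, n_x$, where $\mu=\langle DYn_x,n_x\rangle$. Also $\dv Y=H+\mu$, so that $\mu-q=f-H$. This gives (\ref{bdry}). It also shows that $f-H$ is an eigenvalue of $DY-qI$, and hence is non-negative.
\end{proof}

\begin{lemma}\label{reilly}
Let $V$ be a bounded smooth vector field on $\inter L$ such that $\tr((DY-qI)DV)$ is bounded from below. Then
$$\int_L\Big(\tr\big((DY-qI)DV\big)+\langle\nabla f,V\rangle\Big)\leq \beta\,\sup|V|.$$
\end{lemma}
\begin{proof}
We have $\sum_i\partial_i(\partial_jY_i-q\delta_{ij})=\partial_j(\dv Y-q)=\partial_jf$, and therefore
\begin{equation}\label{bochner}
\dv\big((DY-qI)V\big)=\tr\big((DY-qI)DV\big)+\langle\nabla f,V\rangle.
\end{equation}
Assume that $0\in\inter L$, and let $r<1$. The integral of (\ref{bochner}) over $rL$ equals
$$r^{n-1}\int_{\partial L}\big\langle V(rx),(DY-qI)^T(rx)\,n_x\big\rangle.$$
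It remains to let $r\to1$ and to use (\ref{bdry}).
\end{proof}

For $f=0$ and $Y=V$ a gradient, (\ref{bochner}) is the Bochner identity which underlies Reilly's formula.

We now choose $V$. Let $E$ be a bounded set of finite perimeter and positive volume, and put $\rho=|E|/|L|$. Let $\sigma$ be the image under $\nabla u$ of the uniform probability measure on $L$. It has the positive density $\det\nabla^2u^*/|L|$ on $\R^n$.

We use the theorem of Brenier and McCann \cite{Br}, \cite{McC95}, \cite{McC97}. It states that any absolutely continuous probability measure is pushed forward to any other one by the gradient of a convex function. Moreover, almost everywhere, the Monge-Amp\`ere equation holds with the Alexandrov Hessian, and the Legendre transform provides the inverse map and the inverse Hessian.

Let $\Theta$ be such a function for $\sigma$ and the uniform probability measure on $E$, and let $\Psi=\Theta^*$. As $\sigma$ has a positive density, $\Theta$ is finite on $\R^n$, and $\nabla\Theta\in E$ almost everywhere. On $\inter L$ define
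$$S=\nabla\Theta(\nabla u),\quad U=\nabla^2u,\quad A=U^{\frac12}\nabla^2\Phi(\nabla u)U^{\frac12},\quad T=U^{\frac12}\nabla^2\Theta(\nabla u)U^{\frac12}.$$
Then $S$ pushes the uniform measure on $L$ to that on $E$. Almost everywhere we have $T>0$ and
\begin{equation}\label{MA}
\det T=\rho,\qquad \nabla\Psi(S)=\nabla u,\qquad \nabla^2\Psi(S)=\big(\nabla^2\Theta(\nabla u)\big)^{-1}.
\end{equation}
The symmetric matrix $A$ is similar to $DY$, so $A>0$ and $A\geq qI$. Finally, put
$$R_1=P(E)-\rho\int_L\tr(AT^{-1}),\qquad R_2=\int_L\tr\big(A(T^{-1}-I+\log T)\big).$$
Note that $R_2\geq0$, since $s^{-1}-1+\log s\geq 0$ for $s>0$.

\begin{lemma}\label{remainder}
We have $R_1\geq0$. Moreover, if $\Psi$ is finite on an open set $O$ and $|\nabla\Psi|\leq k$ almost everywhere on $O$, then
$$R_1\geq\Big(1-\frac{k}{\sqrt{1+k^2}}\Big)P(E;O).$$
\end{lemma}
\begin{proof}
The first claim is the case $O=\emptyset$ of the second. For $N>k$ let
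$$\Psi_N(y)=\max_{|p|\leq N}\big(\langle y,p\rangle-\Theta(p)\big).$$
This convex function is finite on $\R^n$. It agrees with $\Psi$ on $O$, and also near every point at which $\Psi$ is differentiable with $|\nabla\Psi|<N$. Let $\Psi_{N,\varepsilon}$ be its mollification, and let $Z_\varepsilon=\nabla\Phi(\nabla\Psi_{N,\varepsilon})$. Then $|Z_\varepsilon|\leq1$ and $\dv Z_\varepsilon\geq0$ everywhere, and $\limsup_{\varepsilon\to0}|Z_\varepsilon|\leq k/\sqrt{1+k^2}$ at every point of $O$.

The divergence theorem gives $\int_E\dv Z_\varepsilon\leq\int_{\partial^*E}|Z_\varepsilon|$. Applying Fatou's lemma on both sides, we get
$$\int_{E\cap\{|\nabla\Psi|<N\}}\tr\big(\nabla^2\Phi(\nabla\Psi)\nabla^2\Psi\big)\leq P(E)-\Big(1-\frac{k}{\sqrt{1+k^2}}\Big)P(E;O).$$
By (\ref{MA}), the left hand side tends to $\rho\int_L\tr(AT^{-1})$ as $N\to\infty$.
\end{proof}

\begin{proposition}\label{key}
With the notation above,
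\begin{equation}\label{key1}
\frac{P(E)}{\rho}-P(L)+\beta\diam(E\cup L)+\log\rho\int_Lq\ \geq\ \int_L\langle\nabla f,S-x\rangle+\frac{R_1}{\rho}+R_2.
\end{equation}
Consequently, if $f+g$ is constant, then
\begin{equation}\label{key2}
\frac{\F_g(E)}{\rho}-\F_g(L)+\beta\diam(E\cup L)+\log\rho\int_Lq\ \geq\ \frac{R_1}{\rho}+R_2.
\end{equation}
\end{proposition}
\begin{proof}
Let $\Theta_\varepsilon$ be the mollification of $\Theta$, and let $V_\varepsilon=\nabla\Theta_\varepsilon(\nabla u)-x$. Since $\nabla\Theta_\varepsilon$ takes values in the closed convex hull of $E$, we have $|V_\varepsilon|\leq\diam(E\cup L)$. Define $T_\varepsilon\geq0$ like $T$, with $\Theta_\varepsilon$ in place of $\Theta$. Conjugating by $U^{1/2}$, we find
$$\tr\big((DY-qI)DV_\varepsilon\big)=\tr\big((A-qI)(T_\varepsilon-I)\big)\geq-\tr(DY-qI),$$
and the right hand side is bounded. Lemma \ref{reilly} and Fatou's lemma give
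\begin{equation}\label{null}
\int_L\tr\big((A-qI)(T-I)\big)+\int_L\langle\nabla f,S-x\rangle\leq\beta\diam(E\cup L).
\end{equation}
On the other hand, $\int_L\tr A=P(L)$, and so
\begin{equation}\label{per}
\frac{P(E)}\rho-P(L)=\frac{R_1}{\rho}+\int_L\tr\big(A(T^{-1}-I)\big).
\end{equation}
Since $A-qI\geq0$, $T-I\geq\log T$ and $\tr\log T=\log\rho$, we have almost everywhere
$$\tr\big(A(T^{-1}-I)\big)+\tr\big((A-qI)(T-I)\big)\geq\tr\big(A(T^{-1}-I+\log T)\big)-q\log\rho.$$
Integrating this and using (\ref{null}) and (\ref{per}), we obtain (\ref{key1}). If $f+g$ is constant, then the concavity of $f$ gives
$$\int_L\langle\nabla f,S-x\rangle\geq\int_L\big(g-g(S)\big)=\int_Lg-\frac1\rho\int_Eg,$$
and (\ref{key2}) follows.
\end{proof}

\section{Curvature estimates for the hull}

In this section $K\subset\R^n$ is a convex body with $C^2$ boundary and diameter $d$, and $f\in C^1(\R^n)$ is a concave function with $H=f$ on $\partial K$. Define
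$$\widehat K=\big\{(\EE X,t):\ X\text{ is a random vector in }K,\ \ |\EE X|^2+t^2\leq\EE|X|^2\big\}.$$
Equivalently, $\widehat K=\{(z,t):z\in K,\ |z|^2+t^2\leq\psi(z)\}$, where the concave function $\psi$ describes the upper boundary of $\conv\{(x,|x|^2):x\in K\}$. Thus $\widehat K$ is a convex body in $\R^{n+1}$, symmetric in $t$, whose projection onto $\R^n$ is $K$. By Carath\'eodory's theorem it is enough to use random vectors with finitely many values.

The upper half of $\widehat K$ is the hyperbolic convex hull of $K$, although we shall not use this. Let $h=h_{\widehat K}$, and let $\pi$ be the projection onto $\R^n$.

\begin{lemma}\label{dome}
Let $\theta=(\xi,\tau)$ be a unit vector in $\R^n\times\R$ with $\tau\neq0$.
\begin{enumerate}
\item The body $\widehat K$ is contained in a ball of radius at most $d/|\tau|$ whose support function agrees with $h$ at $\theta$.
\item If $h$ is twice differentiable at $\theta$ in the sense of Alexandrov, then the restriction $B$ of $\nabla^2h(\theta)$ to $\theta^\perp$ is positive definite, and
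$$\Sigma(B^{-1})\leq f(\pi\nabla h(\theta)).$$
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\tau>0$. Let $w=(z,t)$ maximize $\langle\cdot,\theta\rangle$ on $\widehat K$. Then $t>0$. Indeed, a random vector equal to $z$ with probability $1-\varepsilon$, and to another fixed point of $K$ otherwise, has mean $z+O(\varepsilon)$ and standard deviation of order $\sqrt\varepsilon$. By maximality, $z=\EE X$ and $t^2=\EE|X-z|^2$ for some $X$ which takes finitely many values $x_i\in K$ with probabilities $\alpha_i>0$.

\smallskip
\textbf{Step 1: a supporting ball.} Put $R=t/\tau\leq d/\tau$ and $c=z-R\xi$, so that $w=(c,0)+R\theta$. For a random vector $X'$ in $K$, let $w(X')\in\widehat K$ be the point $(\EE X',(\EE|X'-\EE X'|^2)^{1/2})$. Then
\begin{equation}\label{dist}
|w(X')-(c,0)|^2=\EE|X'-c|^2.
\end{equation}
Fix $y\in K$. Let $X_\varepsilon$ be equal to $y$ with probability $\varepsilon$, and be distributed as $X$ otherwise. The curve $w(X_\varepsilon)$ is differentiable at $\varepsilon=0$, because $t>0$. Differentiating (\ref{dist}) and using maximality, we get
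$$|y-c|^2-R^2=2R\,\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\langle w(X_\varepsilon),\theta\rangle\leq0.$$
Thus $K$ lies in the ball of center $c$ and radius $R$. By (\ref{dist}), $\widehat K$ lies in the ball of center $(c,0)$ and radius $R$. This proves (1).

Since $\EE|X-c|^2=R^2$, every $x_i$ lies on the sphere $|x-c|=R$. Hence $x_i\in\partial K$, the normal there is $\nu_i=(x_i-c)/R$, and $\sum\alpha_i\nu_i=\xi$. Moreover, the quadratic form
$$Q_i=\II_{x_i}-\frac1RI$$
is non-negative on $\nu_i^\perp$.

\smallskip
\textbf{Step 2: test curves.} For $\eta\in\theta^\perp$, put $\zeta=\pi\eta$ and
$$\gamma_i=\frac{\langle\zeta,\nu_i\rangle}{1-\langle\xi,\nu_i\rangle},\qquad \bar\gamma=\sum\alpha_i\gamma_i,\qquad \Pi_i\eta=\zeta-\gamma_i(\nu_i-\xi).$$
The denominators are positive since $|\xi|<1$, and $\Pi_i$ is a linear map from $\theta^\perp$ to $\nu_i^\perp$. Choose $C^2$ curves $x_i(s)$ in $\partial K$ with $x_i(0)=x_i$ and $\dot x_i(0)=\Pi_i\eta$. For small $|s|$, let $X_s$ take the values $x_i(s)$ with probabilities $\alpha_i(1+s(\gamma_i-\bar\gamma)/R)$, and let $w(s)=w(X_s)$. Then
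$$\pi\dot w(0)=\sum\alpha_i\Pi_i\eta+\sum\alpha_i(\gamma_i-\bar\gamma)\nu_i=\zeta.$$
Further, $|x_i(s)-c|^2=R^2-s^2R\,Q_i(\Pi_i\eta)+o(s^2)$. Writing $Q(\eta)=\sum\alpha_iQ_i(\Pi_i\eta)$, we get from (\ref{dist}) that
$$2R\langle w(s)-w,\theta\rangle+|w(s)-w|^2=-s^2R\,Q(\eta)+o(s^2).$$
The first order terms show that $\dot w(0)\perp\theta$. Since $\pi$ is injective on $\theta^\perp$, it follows that $\dot w(0)=\eta$. The second order terms then give
$$\langle w(s)-w,\theta\rangle=-\frac{s^2}2\langle W\eta,\eta\rangle+o(s^2),\qquad\text{where } W=\frac1RI+Q\ \text{ on }\theta^\perp.$$
Given $\omega\in\theta^\perp$, take $\eta=W^{-1}\omega$. Then
$$h(\theta+s\omega)\geq\langle w(s),\theta+s\omega\rangle=h(\theta)+s\langle w,\omega\rangle+\frac{s^2}2\langle W^{-1}\omega,\omega\rangle+o(s^2).$$
Under the assumption of (2), we conclude that $w=\nabla h(\theta)$ and $B\geq W^{-1}$.

\smallskip
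\textbf{Step 3: the trace.} We claim that the adjoint $\Pi_i^*:\nu_i^\perp\to\theta^\perp$ preserves lengths. Let $e\perp\nu_i$, and put $m=\langle\xi,e\rangle/(1-\langle\xi,\nu_i\rangle)$ and $b=e+m\nu_i$. Then $\langle\Pi_i\eta,e\rangle=\langle\zeta,b\rangle$, so $\Pi_i^*e$ is the orthogonal projection of $(b,0)$ onto $\theta^\perp$. As $\langle b,\xi\rangle=m$, we get
$$|\Pi_i^*e|^2=|b|^2-m^2=|e|^2,$$
which proves the claim. Hence $\tr Q=\sum\alpha_i\tr Q_i$. Since $Q\geq0$ and $f$ is concave,
$$\Sigma(B^{-1})\leq\Sigma(W)\leq\frac{n-1}R+\tr Q=\sum\alpha_iH(x_i)=\sum\alpha_if(x_i)\leq f(z).$$
This proves (2).
\end{proof}

The body $\widehat K$ need not be smooth, but the estimate survives Minkowski averaging.

\begin{proposition}\label{smoothing}
For $\varepsilon\in(0,1)$ there are admissible pairs $(M_\varepsilon,f+\delta_\varepsilon)$, with constants $\delta_\varepsilon\geq 0$, which have the following properties.
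\begin{enumerate}
\item As $\varepsilon\to0$, we have $\delta_\varepsilon\to0$, and $M_\varepsilon\to\widehat K$ and $L_\varepsilon=\pi M_\varepsilon\to K$ in the Hausdorff metric. Moreover, $\beta_\varepsilon=\int_{\partial L_\varepsilon}(f+\delta_\varepsilon-H)\to0$.
\item At a point with unit normal $(\xi,\tau)$, where $|\tau|\geq2\varepsilon$, the principal radii of $M_\varepsilon$ are at most $2d/|\tau|+\varepsilon$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $O$ be a random element of $SO(n+1)$ with a smooth density, such that $\|O-I\|\leq\varepsilon$. We take its law to be invariant under conjugation by the reflection $(x,t)\mapsto(x,-t)$. Define $M_\varepsilon$ by its support function
$$h_\varepsilon(\theta)=\EE\,h(O\theta)+\varepsilon|\theta|.$$
This function is even in the last variable. It is smooth off the origin, since the first term is a convolution on the group with a smooth kernel. Thanks to the second term, $M_\varepsilon$ is of class $C^\infty_+$. Clearly $M_\varepsilon\to\widehat K$ and $L_\varepsilon\to K$.

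Fix a unit vector $\theta=(\xi,\tau)$. The restriction $B_\varepsilon$ of $\nabla^2h_\varepsilon(\theta)$ to $\theta^\perp$ is the inverse of the second fundamental form of $M_\varepsilon$ at the point $\nabla h_\varepsilon(\theta)$. The law of $O\theta$ is absolutely continuous on the sphere, so part (2) of Lemma \ref{dome} applies at $O\theta$ almost surely. By Fatou's lemma applied to second differences,
$$B_\varepsilon\geq\EE\big[O^T\nabla^2h(O\theta)O\,|_{\theta^\perp}\big].$$
The function $\Sigma$ is convex and increasing, and matrix inversion is operator convex and decreasing. Hence $B\mapsto\Sigma(B^{-1})$ is convex and decreasing on positive definite operators. Jensen's inequality, used twice, gives
$$\Sigma(B_\varepsilon^{-1})\leq\EE f(\pi\nabla h(O\theta))\leq f\big(\pi\,\EE\nabla h(O\theta)\big).$$
The point $\nabla h_\varepsilon(\theta)=\EE\,O^T\nabla h(O\theta)+\varepsilon\theta$ is within $C\varepsilon$ of $\EE\nabla h(O\theta)$, and $f$ is locally Lipschitz. Therefore $(M_\varepsilon,f+\delta_\varepsilon)$ is admissible with $\delta_\varepsilon=C'\varepsilon$, where $C$ and $C'$ depend only on $K$ and $f$.

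The integral of $H$ over the boundary is a multiple of an intrinsic volume, and so is continuous in the Hausdorff metric. So is the boundary integral of a fixed continuous function, by the weak continuity of curvature measures \cite[Section 4.2]{Sch}. Thus $\beta_\varepsilon\to\int_{\partial K}(f-H)=0$.

Finally, if $|\tau|\geq2\varepsilon$, then the last coordinate of $O\theta$ is at least $|\tau|/2$ in absolute value. By part (1) of Lemma \ref{dome}, for $\omega\perp\theta$,
$$h(O\theta+O\omega)+h(O\theta-O\omega)-2h(O\theta)\leq\frac{2d}{|\tau|}\big(2\sqrt{1+|\omega|^2}-2\big)\leq\frac{2d}{|\tau|}|\omega|^2.$$
Taking expectations gives (2).
\end{proof}

\section{Proof of Theorem \ref{stationary} and its infinitesimal form}

\begin{proof}[Proof of Theorem \ref{stationary}]
We may assume that $P(E)<\infty$. Let $f=\lambda-g$, with $\lambda$ as in (\ref{EL}), and apply (\ref{key2}) to $E$ and the pairs from Proposition \ref{smoothing}. As $\varepsilon\to0$ we have $\rho\to1$, $\beta_\varepsilon\to0$ and $\F_g(L_\varepsilon)\to\F_g(K)$. The integral of $q$ stays bounded, by Lemma \ref{field}. Since $R_1,R_2\geq0$, we obtain $\F_g(E)\geq\F_g(K)$.
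\end{proof}

Let $\mathcal G$ be the class of functions $g\in C^\infty(\R^n)$ such that $\nabla^2g\geq cI$ on $\R^n$ for some $c>0$. The derivative of $H+g$ under a normal variation $\varphi$ of $\partial K$ is
$$J_g\varphi=-\Delta_{\partial K}\varphi-\|\II\|^2\varphi+\langle\nabla g,n_x\rangle\varphi,$$
where $\|\cdot\|$ is the Hilbert-Schmidt norm.

\begin{lemma}[the infinitesimal form]\label{local}
Let $g\in\mathcal G$, and let $K$ be a convex body with smooth boundary which is stationary for $g$. Then there is $\varepsilon>0$ such that
$$\int_{\partial K}\varphi\,J_g\varphi\geq\varepsilon\int_{\partial K}\varphi^2$$
for every $\varphi\in C^2(\partial K)$ with $\int_{\partial K}\varphi=0$.
\end{lemma}
\begin{proof}
Let $\chi$ be a smooth compactly supported function with $\chi=0$ and $\nabla\chi=n_x$ on $\partial K$. For small $\varepsilon>0$ the function $\tilde g=g-\varepsilon\chi$ is convex, and $K$ is stationary for it. By Theorem \ref{stationary}, $K$ minimizes $\F_{\tilde g}$ among bounded sets of the same volume.

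A smooth $\varphi$ of mean zero is the normal velocity of a volume preserving deformation of $K$. By the classical second variation formula, the second derivative of $\F_{\tilde g}$ along this deformation is $\int_{\partial K}\varphi J_{\tilde g}\varphi$, which is therefore non-negative. Since $J_{\tilde g}=J_g-\varepsilon$, the lemma follows for smooth $\varphi$, and then in general by approximation.
\end{proof}

\section{Existence of stationary bodies}

We now use the continuity method. Convexity is preserved by a maximum principle, as in the deformation arguments going back to Caffarelli and Friedman \cite{CF}.

\begin{proposition}\label{existence}
For every $g\in\mathcal G$ and $v>0$ there is a convex body of class $C^\infty_+$ and volume $v$ which is stationary for $g$.
\end{proposition}
\begin{proof}
Put $g_t=(1-t)|x|^2+tg\in\mathcal G$, and let $\mathcal T$ be the set of $t\in[0,1]$ for which the statement holds for $g_t$. The centered ball shows that $0\in\mathcal T$. We check that $\mathcal T$ is open and closed.

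Let $t_0\in\mathcal T$, with body $K$ and multiplier $\lambda_0$, and fix $\alpha\in(0,1)$. For small $\varphi\in C^{2,\alpha}(\partial K)$, let $K_\varphi$ be the body bounded by $\{x+\varphi(x)n_x\}$. It is convex and has positive curvature. Consider the map
$$(\varphi,\lambda,t)\mapsto\big((H_{\partial K_\varphi}+g_t)(x+\varphi n_x)-\lambda,\ |K_\varphi|-v\big)\in C^{\alpha}(\partial K)\times\R.$$
Its derivative in $(\varphi,\lambda)$ at $(0,\lambda_0,t_0)$ is
$$(\varphi,\ell)\mapsto\Big(J_{g_{t_0}}\varphi-\ell,\ \int_{\partial K}\varphi\Big),$$
a Fredholm operator of index zero. An element of its kernel satisfies $\int\varphi J_{g_{t_0}}\varphi=\ell\int\varphi=0$, and so vanishes by Lemma \ref{local}. The implicit function theorem and elliptic regularity show that $\mathcal T$ is open in $[0,1]$.

Now let $t_k\in\mathcal T$ converge to $t$, with bodies $K_k$ and multipliers $\lambda_k$. By Theorem \ref{stationary}, $\F_{g_{t_k}}(K_k)$ does not exceed the energy of the centered ball of volume $v$. Hence the integrals $\int_{K_k}|x|$ are bounded. For any convex body $K$,
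\begin{equation}\label{bounded}
\int_K|x|\,dx\geq\frac{|K|}{2\cdot 4^{n}}\max_{x\in K}|x|,
\end{equation}
as one sees by integrating over $y+\frac14(K-y)$, where $y$ attains the maximum. So the bodies $K_k$ are uniformly bounded, and a subsequence converges to a convex body $K$ of volume $v$.

The numbers $\lambda_kP(K_k)=\int_{\partial K_k}(H+g_{t_k})$ are bounded, and hence so are the $\lambda_k$. By (\ref{EL}) and convexity, all principal curvatures of $K_k$ are uniformly bounded. Thus the boundaries are locally graphs with uniform $C^{1,1}$ bounds. Schauder estimates for the equation (\ref{EL}) then bound all their derivatives. Consequently, $K$ has smooth boundary and is stationary for $g_t$.

It remains to show that $\II>0$ on $\partial K$. Suppose that $\II\,e=0$ for a unit tangent vector $e$ at some point. Extend $e$ by parallel transport along the geodesics from this point. The function $\II(e,e)\geq0$ then has a minimum there, so $(\Delta\II)(e,e)\geq0$. On the other hand, Simons' identity \cite{Sim} states that
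$$\Delta\II=\nabla^2_{\partial K}H+H\,\II^2-\|\II\|^2\,\II.$$
Together with (\ref{EL}) and $\II\,e=0$, it gives $(\Delta\II)(e,e)=-\langle\nabla^2g_t\,e,e\rangle<0$. This contradiction shows that $t\in\mathcal T$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Adding a constant, we assume that $g\geq0$. Below, $c$ and $C$ denote positive constants which do not depend on the index $j$.

\medskip
\textbf{Step 1: approximation.} Since $g$ is convex and tends to infinity, $g\geq a|x|-b$ for some $a,b>0$. Write $g=\sup_i\ell_i$ for a sequence of affine functions which begins with $0$ and the $2n$ functions $\pm ax_k-b$. For $j>2n$ put
$$g_j=\frac1j\log\Big(\frac1j\sum_{i\leq j}e^{j\ell_i}\Big)+\frac{|x|^2}j.$$
Then $g_j\in\mathcal G$ and
\begin{equation}\label{approx}
\max_{i\leq j}\ell_i-\frac{\log j}{j}\leq g_j\leq g+\frac{|x|^2}j.
\end{equation}
In particular, $g_j\to g$ pointwise, $g_j\geq-1$, and $g_j\geq c|x|-C$.

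By Proposition \ref{existence} there is a body $K_j$ of volume $v$ which is stationary for $g_j$, with a multiplier $\lambda_j$. Using Theorem \ref{stationary}, compare it with a fixed convex body of volume $v$ contained in $\inter\{g<\infty\}$. This gives $\F_{g_j}(K_j)\leq C$. By (\ref{bounded}) the bodies $K_j$ are uniformly bounded. We pass to a subsequence along which they converge to a convex body $K$ of volume $v$. By Fatou's lemma,
\begin{equation}\label{lsc}
\F_g(K)\leq\liminf_j\F_{g_j}(K_j)<\infty.
\end{equation}

We claim that the $\lambda_j$ are bounded. Clearly $\lambda_j\geq-1$. The connected set $\inter\{g<\infty\}$ meets $K$ by (\ref{lsc}), and it meets the complement of $K$ because its volume exceeds $v$. So it contains a point of $\partial K$. On a small open ball $O$ about this point we have $g_j\leq C$, and hence
$$(\lambda_j-C)P(K_j;O)\leq\int_{\partial K_j}H\leq C.$$
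Since $\liminf P(K_j;O)\geq P(K;O)>0$, the claim follows.

Apply Proposition \ref{smoothing} to $K_j$ and $\lambda_j-g_j$, with $\varepsilon=\varepsilon_j\to0$ sufficiently fast. We obtain admissible pairs $(M_j,f_j)$ such that $f_j+g_j$ is constant, these constants are bounded, and the $M_j$ are uniformly bounded. Marking the objects of Section 2 with the index $j$, we may also arrange that
\begin{equation}\label{choice}
L_j\to K,\qquad \beta_j\to0,\qquad \F_{g_j}(L_j)-\F_{g_j}(K_j)\to0,
\end{equation}
and in fact that $\beta_j\leq1/j$. By Lemma \ref{field}, the integrals $\int_{L_j}q_j$ are bounded.

\medskip
\textbf{Step 2: the inequality.} Let $|E|=v$ and $\F_g(E)<\infty$. Put $E_j=E\cap\{|x|<j^{1/4}\}$. Intersection with a convex set does not increase the perimeter, so (\ref{approx}) gives
$$\F_{g_j}(E_j)\leq\F_g(E)+vj^{-1/2}.$$
Apply (\ref{key2}) to $(M_j,f_j)$ and $E_j$, for large $j$. We have $\rho_j\to1$ and $\beta_j\diam(E_j\cup L_j)\to0$. In view of (\ref{lsc}) and (\ref{choice}), we get
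$$\F_g(E)-\F_g(K)\geq\limsup_j\,(R_{1,j}+R_{2,j})\geq0.$$
Thus $K$ is a minimizer. From now on we assume that $E$ is a minimizer as well, so that
\begin{equation}\label{vanish}
R_{1,j}\to0,\qquad R_{2,j}\to0.
\end{equation}

\medskip
\textbf{Step 3: $E$ is convex.} Let $G$ be the interior of the convex hull of the set of density points of $E$. Then $|E\setminus G|=0$. Given a point of $G$, choose an open ball $O$ about it whose closure lies in the interior of the convex hull of finitely many density points. Choose $r$ so that these density points lie in $B_r=\{|x|<r\}$. By continuity and compactness,
$$m=\min_{y\in\overline O,\ |e|=1}\ \int_{E\cap B_r}\langle e,y'-y\rangle_+\,dy'>0.$$

Let $j>r^4$. The convex function $\Psi_j$ is finite almost everywhere on $E\cap B_r$, and hence it is finite on $O$. Let $y\in O$ be a point of differentiability, and let $p=\nabla\Psi_j(y)$. By the monotonicity of $\nabla\Psi_j$, for almost every $y'\in E\cap B_r$,
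$$\langle p,y'-y\rangle\leq\langle\nabla\Psi_j(y'),y'-y\rangle\leq2r|\nabla\Psi_j(y')|.$$
Integrating the positive part and using (\ref{MA}), we get
$$m|p|\leq2r\int_{E_j}|\nabla\Psi_j|=2r\rho_j\int_{L_j}|\nabla u_j|\leq C,$$
because the last integral is at most the surface area of $M_j$. Lemma \ref{remainder} now gives
$$P(E;O)=P(E_j;O)\leq CR_{1,j}\to0.$$
Therefore $P(E;G)=0$, and the indicator function of $E$ is almost everywhere constant on the connected set $G$. It follows that $E=G$ up to a null set. An open convex set of finite volume is bounded, so we may assume that $E$ is a convex body. Then $E_j=E$ for large $j$.

\medskip
\textbf{Step 4: $E$ is a translate of $K$.} Normalize $\Theta_j(0)=0$. Since $\nabla\Theta_j\in E$ almost everywhere, the $\Theta_j$ are uniformly Lipschitz, and $\Theta_j\leq h_E$. The functions $u_j^*=h_{M_j}(\cdot,-1)$ are also uniformly Lipschitz, and $h_{L_j}\leq u_j^*\leq h_{L_j}+C$. Along a subsequence, $\Theta_j-u_j^*$ converges locally uniformly to a function $\phi$ with
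$$\phi\leq h_E-h_K.$$

We show that $\phi$ is convex. Fix $r>0$, and consider the points of $\partial M_j$ with normal $(p,-1)/\Phi(p)$, where $|p|\leq r$. By admissibility, the principal curvatures there are at most $\sup f_j\leq C$. For large $j$ they are at least $c$, by part (2) of Proposition \ref{smoothing}. At these points we thus have
$$A_j\geq cI,\qquad cI\leq\nabla^2u_j^*(p)\leq CI,$$
with constants depending on $r$.

Let $s_j(p)$ be the smallest eigenvalue of $T_j$ at $x=\nabla u_j^*(p)$. We have $s^{-1}-1+\log s\geq\frac12(1-s)_+^2$ for $s>0$. Changing variables from $x$ to $p$, we obtain
$$\int_{|p|\leq r}(1-s_j)_+^2\,dp\leq CR_{2,j}\to0.$$
By the definition of $T_j$, we have $\nabla^2\Theta_j\geq s_j\nabla^2u_j^*$ almost everywhere. The singular part of the Hessian of $\Theta_j$ is non-negative, and $u_j^*$ is smooth. So on $\{|p|<r\}$ the distributional Hessian of $\Theta_j-u_j^*$ is at least $-C(1-s_j)_+I$. Passing to the limit, and recalling that $r$ is arbitrary, we see that $\phi$ is convex on $\R^n$.

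In particular $\phi$ has an affine minorant. Thus, for some $y\in\R^n$,
$$h_E(p)-h_K(p)\geq\langle y,p\rangle-C\qquad\text{for all }p\in\R^n.$$
By homogeneity the constant may be dropped, which means that $K+y\subset E$. The two bodies have the same volume, and so $E=K+y$. \qed

\section{Proof of Theorem \ref{BM}}

By the Brunn-Minkowski inequality, $v\leq|\Omega|$. If $v=|\Omega|$, then by its equality case $\Omega_0$ and $\Omega_1$ are translates of each other and $v_0=v_1=v$, and there is nothing to prove.

Suppose that $v<|\Omega|$. Let $g$ be zero on $\Omega$ and $+\infty$ outside, and take $g_j$, $(M_j,f_j)$ and $K$ from Step 1 of the previous section. For $i=0,1$, let $E^i\subset\Omega_i$ be a set of finite perimeter and volume $v_i$. Let $S^i_j$ be the map of Section 2 associated with $(M_j,f_j)$ and $E^i$.

The map $S_j=(1-t)S_j^0+tS_j^1$ takes values in $\Omega$ almost everywhere. By the convexity of $g_j$ and (\ref{approx}),
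$$\int_{L_j}\langle\nabla f_j,S_j-x\rangle\geq\int_{L_j}\big(g_j-g_j(S_j)\big)\geq\int_{L_j}g_j-\frac Cj.$$
Now add the inequalities (\ref{key1}) for $E^0$ and $E^1$ with weights $1-t$ and $t$. The terms with $\beta_j$ tend to zero. The bounded quantity $\int_{L_j}q_j$ appears with the coefficient
$$(1-t)\log\frac{v_0}{|L_j|}+t\log\frac{v_1}{|L_j|}=\log\frac v{|L_j|},$$
which tends to zero as well. Using (\ref{lsc}) and (\ref{choice}), we conclude that
$$v\Big((1-t)\frac{P(E^0)}{v_0}+t\,\frac{P(E^1)}{v_1}\Big)\geq\liminf_j\F_{g_j}(L_j)\geq\F_g(K)\geq I_\Omega(v).$$
Taking the infimum over $E^0$ and $E^1$ completes the proof. \qed

\end{document}
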